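\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\DontPrintSemicolon
\SetKwProg{Proc}{Procedure}{:}{}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Oh}{\widehat O}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\op}[1]{\textnormal{\textsc{#1}}}
\newcommand{\stitle}[1]{\vspace{1ex}\noindent{\bf #1}}

\begin{document}

\title{Simulating a random walk in time almost linear in its range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
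A random walk can spend nearly all its time on transitions it has already
used. We show that these repetitions are almost free. Given local access
to an arbitrary Markov chain, directed and weighted, we sample the $R$
distinct transitions of a walk in order of first use, together with the
state where it stops, in $R^{1+o(1)}$ time. The length of the walk and
the total variation error enter only through their logarithms. The
algorithm rests on a data structure that samples the exit point of an
adaptively growing set in subpolynomial amortized time. As a consequence,
on an undirected graph we find in $\eps^{-1-o(1)}$ time a single set that
carries an $\eps$-approximation of the $t$-step distribution for every
$t$. This extends the recent Personalized PageRank bound of Li, Xu, Yang,
and Zhou to the heat kernel, with no dependence on the diffusion time.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

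Start a walk at a node $s$ and stop it with probability $\alpha$ before
each step. The law of its last state is the Personalized PageRank (PPR)
vector of $s$. The Push algorithm of Andersen, Chung, and
Lang~\cite{ACL06} approximates this vector on an undirected graph in
$O(1/(\alpha\eps))$ time, with error at most $\eps d_v$ at each vertex
$v$ of degree $d_v$. We call this an \emph{ACL $\eps$-approximation}.
The factor $1/\alpha$ pays for mass that returns to vertices already
explored. After the improvements in~\cite{WY26,CWY26,Zho26}, Li, Xu,
Yang, and Zhou~\cite{LXYZ26} removed this factor and obtained
$\eps^{-1-o(1)}$ time with idealized linear solves.

Revisits are also the bottleneck in simulating the walk itself. In
kinetic Monte Carlo, a trajectory may make a huge number of moves within
a small basin. The standard remedy is to solve a linear system and jump
to the exit of the basin~\cite{Nov95,AB14,DF26}. The jump may reveal only
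one new state, so repeating it has quadratic cost in the worst case.
Kelner and M\k{a}dry~\cite{KM09} used such jumps to sample spanning
trees, and this line of work~\cite{MST15} led to Schild's almost linear
time algorithm~\cite{Sch18}. These methods preprocess a whole undirected
graph, and they return the tree of first entrances but not the order of
discovery. Random walks also underlie dynamic data structures for
effective resistances~\cite{DGGP19,PSYZ26}. The recent incremental
structure of Goranci et al.~\cite{GKPZZ26} has subpolynomial update time.
It gives $(1\pm\eps)$ estimates on undirected graphs against an oblivious
adversary, whereas a simulation needs accurate samples and is driven by
its own answers. We therefore ask: \emph{can every Markov chain be
simulated at a cost that depends only on what the walk discovers?}

\begin{definition}[Record of a walk]
Run a Markov chain from $s$, stopping with probability $\alpha$ before
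each step. Its \emph{record} lists the distinct transitions used, in
order of first use, followed by the state at which the walk stops.
\end{definition}

Writing down $R$ items takes $\Omega(R)$ time. We match this up to a
factor
\[
 \Gamma(n,\Lambda)=\Lambda^{O(1)}
 \exp\bigl(O(\sqrt{\log n\log\Lambda})\bigr).
\]
This is at most $n^\gamma\Lambda^{O(1/\gamma)}$ for every
$\gamma\in(0,1)$, and it is $n^{o(1)}$ whenever $\Lambda=n^{o(1)}$.

\begin{theorem}[Main result]\label{thm:main}
Given local access to a Markov chain of maximum out-degree $\Delta$, a
state $s$, and $\alpha,\delta\in(0,1)$, one can output the record item by
item, with total variation error at most $\delta$ for the whole output.
For every $R\ge2$, the first $R$ items are produced within time
$R\cdot\Gamma(R,\Lambda)$, where $\Lambda=\log(4R\Delta/(\alpha\delta))$.
\end{theorem}

The chain may be infinite and need not be reversible, and there is no
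preprocessing. A walk that runs until absorption, with expected length at
most $T$, is covered by taking $\alpha=\delta/T$. Thus walks of length
$\exp(R^{o(1)})$ are simulated in $R^{1+o(1)}$ time. The algorithm does
not report how many steps it has skipped. To our knowledge, no
subquadratic bound in $R$ was known, even for unweighted undirected
graphs; see Table~\ref{tab}.

\begin{table}[h]
\centering
\caption{Sampling a record with $R$ items. Logarithms of
$\Delta/(\alpha\delta)$ are suppressed.}\label{tab}
\begin{tabular}{lll}
\toprule
Method & Chains & Time\\
\midrule
Step by step & all & $O(1/\alpha)$ expected\\
Step by step~\cite{BF96} & undirected, unweighted & $O(R^2)$ expected\\
One solve per new state~\cite{Nov95,AJSS19} & all & $\Ot(R^2)$\\
\midrule
\textbf{This work} & all & $R^{1+o(1)}$\\
\textbf{Lower bound} & & $\Omega(R)$\\
\bottomrule
\end{tabular}
\end{table}

Theorem~\ref{thm:main} follows from a data structure. Call a chain
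\emph{binary} if each state has at most two successors. Every chain
reduces to a binary one (Section~\ref{sec:prelim}).

\begin{theorem}[Exit sampler]\label{thm:ds}
For a binary chain, one can maintain a set $S$, initially empty, under
two operations: $\op{Insert}(v)$ adds $v$ to $S$, and $\op{Exit}(x)$
returns the first state outside $S$ on a fresh walk from $x$. Suppose the
expected time to leave $S$, from any state, never exceeds a given $T\ge1$.
Operations may depend on earlier answers. The whole sequence of answers
has total variation error at most $\delta$. For every $n\ge2$, the first
$n$ operations take total time at most
$n\cdot\Gamma(n,\log(4nT/\delta))$.
\end{theorem}

For example, internal diffusion limited aggregation (IDLA) repeatedly
inserts the answer to $\op{Exit}(s)$. So a cluster of $N$ particles can
be sampled in $N^{1+o(1)}$ time on every bounded-degree undirected graph.
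Fast methods were known for lattices~\cite{FL13,BKPPT14}. A variant of
this cluster serves as an active set for all diffusions at once.

\begin{theorem}[One set for all diffusions]\label{thm:diff}
Let $X$ be simple random walk on an unweighted undirected graph, started
at a nonisolated vertex $s$, and let $0<\eps\le1/2$. In
$\eps^{-1-o(1)}$ time one can find a set $S$ of volume
$O(\eps^{-1}\log^2(1/\eps))$ such that, with probability at least
$1-\eps$,
\begin{equation}\label{eq:universal}
 \Pr[X_t=v\text{ and }\{X_0,\dots,X_t\}\not\subseteq S]\le\eps d_v/2
 \qquad\text{for all $t\ge0$ and all $v$.}
\end{equation}
Given such a set, an ACL $\eps$-approximation of the PPR vector for any
$\alpha$, or of the heat kernel $e_s^{\mathsf T}\exp(-t(I-P))$ for any
$t\ge0$, can be computed with high probability in
$\eps^{-1}\log^{O(1)}(1/\eps)$ time.
\end{theorem}

For PPR this recovers the bound of~\cite{LXYZ26}, with one set for all
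$\alpha$ and with approximate solves. For the heat kernel, the earlier
local bounds we know of grow with $t$~\cite{KG14,YXW19}.

\subsection{Overview of our method}

We first treat a fixed set $U$ (Section~\ref{sec:static}). Tabulating all
exit probabilities is too expensive. Instead we cover $U$ by much smaller
cells, grouping states whose PPR vectors are close. The walk can leave
only polylogarithmically many cells before it has forgotten most of its
starting point, in the sense that the remaining exit matrix has small
numerical rank. We simulate these few cell exits recursively and sample
the rest from a low-rank factorization. The tools are Cauchy
sketches~\cite{Ind06}, shifted grids~\cite{Cha98}, and randomized range
finding~\cite{HMT11}. The choice between small sets and low rank is in
the spirit of Arora, Barak, and Steurer~\cite{ABS15}.

The main difficulty is growth (Sections~\ref{sec:dynamic}
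and~\ref{sec:proofs}). One new state can change the exit law of every old
state, and on a path this happens at each insertion. We therefore keep
exit samplers for several subsets of $S$ that lag behind $S$ by different
amounts. The lag is measured by the probability of hitting a random set
of terminals, and random terminals are borrowed from dynamic Schur
complements~\cite{DGGP19}. Each subset is maintained by the logarithmic
method~\cite{BS80}, with blocks joined by Schwarz-type alternation. A
dyadic schedule of thresholds, similar to those used for incremental
shortest paths~\cite{PVW20}, ensures that each state takes part in few
rebuilds. Since every answer has the correct law whatever the internal
state is, an adaptive user learns nothing about that state.

\stitle{AI Declaration.} The results and the text of this paper were
produced by an AI model.

\section{Preliminaries}\label{sec:prelim}

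Let $P$ be a row-stochastic matrix on a countable set $V$, and let
$X_0,X_1,\dots$ be the walk. We count operations on real numbers, draws
from the uniform, Gaussian, and Cauchy laws, and local queries. A query
returns the out-degree of a state, or its $i$th successor together with
the total probability of its first $i$ successors. On unweighted graphs
these are the usual degree and neighbor queries. If only plain weighted
lists are available, add the time to read the lists of the visited states.

To make a chain binary, replace the transitions out of $u$ by a balanced
binary tree. Its leaves are \emph{edge states} $(u,v)$, and $(u,v)$ moves
to $v$. The branching probabilities at a tree node are found with $O(1)$
queries. Through Section~\ref{sec:proofs}, chains are binary unless
stated otherwise.

For a finite set $U$, let $\tau_U=\min\{t\ge0:X_t\notin U\}$, and let
$H_U(x,\cdot)$ be the law of $X_{\tau_U}$ when $X_0=x$. Thus
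$H_U(x,x)=1$ for $x\notin U$. Write $P_U$ for the restriction of $P$ to
$U\times U$, and $\partial U$ for the successors of $U$ outside $U$. Call
$U$ \emph{$T$-transient} if $\E_x\tau_U\le T$ for all $x$; its subsets
are then $T$-transient too. For a matrix, $\norm{\cdot}_\infty$ is the
largest $\ell_1$ norm of a row.

\begin{lemma}[Composition]\label{lem:compose}
Starting from $x$, repeatedly choose a set $A\subseteq U$, in any way
depending on the past, and replace the current state $y$ by a fresh
sample from $H_A(y,\cdot)$. If this process leaves $U$ almost surely, its
first state outside $U$ has law $H_U(x,\cdot)$.
\end{lemma}

\begin{proof}
We have $H_AH_U=H_U$. So for each $z$, the value $H_U(y,z)$ at the
current state $y$ is a bounded martingale.
\end{proof}

\stitle{Parameters.} Fix $n\ge2$, $T$, and $\delta$. With $C_0$ a large
constant, put
\[
 \Lambda=\lceil\log_2(nT/\delta)\rceil+C_0,\qquad
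 \zeta=2^{-\Lambda^2},\qquad
 L=\bigl\lceil\sqrt{\log n/\log\Lambda}\,\bigr\rceil,\qquad
 k=\lfloor n^{1/L}\rfloor+1.
\]
Then $k^L>n$. The notation $\Ot$ hides factors $\Lambda^{O(1)}$, and
$\Oh$ hides factors $k^{O(1)}\Lambda^{O(L)}$. The latter are at most
$\Gamma(n,\Lambda)$, and in particular $2^{O(\Lambda)}$. A quantity is
\emph{negligible} if it is at most $2^{O(\Lambda)}\zeta$. A sum of
$2^{O(\Lambda)}$ negligible terms is negligible, and is below $\delta$
when $C_0$ is large.

\begin{lemma}[Linear solver~\cite{AJSS19,CKK18}]\label{lem:solve}
Let $A\ge0$ be a square matrix with dimension and number of nonzero
entries at most $m$. Suppose it has spectral radius below $1$ and
$\norm{(I-A)^{-1}}_\infty\le T$. Given $f$ and $0<\xi<1/2$, one can
compute $(I-A)^{-1}f$, or $(I-A^{\mathsf T})^{-1}f$, to Euclidean error
$\xi\norm f_2$ with probability $1-\xi$ in time $m\log^{O(1)}(mT/\xi)$.
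\end{lemma}

This is Theorem~2 of~\cite{AJSS19}, run with the solver of~\cite{CKK18}.
The failure probability is reduced by checking the residual and
repeating. We take $\xi=\zeta^{O(1)}$, so a solve on a $T$-transient set
$U$ of at most $n$ states costs $\Ot(|U|)$.

\section{The exit sampler for a fixed set}\label{sec:static}

\begin{theorem}\label{thm:static}
Let $U$ be a $T$-transient set of at most $n$ states. In $\Oh(|U|)$ time
one can build a sampler whose calls take $\Oh(1)$ time. Except with
negligible probability over the construction, for every $x$ its output is
within negligible total variation distance of $H_U(x,\cdot)$.
\end{theorem}

Write $N=|U|$ and $\tau=\tau_U$. If $N\le k$, we tabulate $H_U$ by
Gaussian elimination. So assume $N>k$, and set
\[
 J=\lceil\log_2(32T)\rceil,\qquad \kappa=\frac1{32J},\qquad
 \ell=4\Lambda^2,\qquad \eta=\frac{\kappa}{300\Lambda\ell}.
\]

\subsection{Making cells from PageRank vectors}

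A \emph{$j$-clock} rings at each time independently with probability
$2^{-j}$. If $\sigma\ge0$ is its first ring, define
\[
 \mu^j_x(y)=\Pr\nolimits_x[\sigma<\tau,\ X_\sigma=y]
 =2^{-j}\bigl(I-(1-2^{-j})P_U\bigr)^{-1}(x,y).
\]
This is the PPR vector of $x$ for the walk killed on leaving $U$.

Draw $\ell$ vectors in $\mathbb R^U$ with independent standard Cauchy
entries. Their positive and negative parts are $2\ell$ nonnegative
\emph{test vectors}. For $0\le j\le J$, let
$\Phi^j(x)\in\mathbb R^{2\ell}$ have coordinates
$\ln(1+\langle\mu_x^j,h\rangle)$, where $h$ ranges over the test vectors.
Compute $\widetilde\Phi^j$, within $\eta/4$ of $\Phi^j$ in every
coordinate.

Take the $2\ell+1$ grids of half-open cubes of side $2\eta(2\ell+1)$,
shifted by $2\eta a\mathbf 1$ for $a=0,\dots,2\ell$. A \emph{cell of
scale $j$} is the set of states whose image under $\widetilde\Phi^j$ lies
in one cube. Each state lies in $(2\ell+1)(J+1)=\Ot(1)$ cells in all. An
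open interval of length $2\eta$ contains a cut point of at most one grid.
Since there are more grids than coordinates, some cube contains the open
$\ell_\infty$ ball of radius $\eta$ around $\widetilde\Phi^j(x)$. Let
$C^j(x)$ be its cell.

\begin{lemma}[Cells]\label{lem:cells}
The cells are computed in $\Ot(N)$ time. Except with negligible
probability, all test vectors are bounded by $1/\zeta$, and the following
hold for every $j\le J$.
\begin{enumerate}
\item[(a)] If $y\in U\setminus C^j(x)$, then
$\norm{\Phi^j(x)-\Phi^j(y)}_\infty\ge\eta/2$.
\item[(b)] If $x,y$ share a cell of scale $j$, then
$\norm{\mu^j_x-\mu^j_y}_1\le\kappa$.
\end{enumerate}
\end{lemma}

Assume these conclusions. A cell is \emph{small} if it has at most $N/k$
states, and \emph{large} otherwise. By (b), cells of scale $0$ are
singletons. So we can let $j(x)$ be the largest $j\le J$ for which
$C^j(x)$ is small, and put $C(x)=C^{j(x)}(x)$.

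\subsection{Making the remaining walk low rank}

A \emph{hop} from $x\in U$ runs the walk until it leaves $C(x)$, and its
scale is $j(x)$. Let $Q(x,y)=H_{C(x)}(x,y)$ for $x,y\in U$.

A hop that ends in $U$ changes $\Phi^{j(x)}$ noticeably, and a martingale
argument shows that this happens only a few times before a clock of that
scale rings. At the next scale, $x$ lies in one of a few large cells, so
its PPR vector is close to one of a few fixed vectors. This gives the
first lemma, and the second follows by taking powers.

\begin{lemma}[Domination]\label{lem:dom}
There are $p=\Ot(1)$ and a measure $\nu$ on $U$ of mass $\Ot(k)$ such that
$\sum_y(Q^p(x,y)-\nu(y))_+\le1/8$ for every $x\in U$.
\end{lemma}

\begin{lemma}[Low rank]\label{lem:rank}
Let $q=4p\Lambda^2$, and let $M=Q^qH_U\in\mathbb R^{U\times\partial U}$.
Then $M=M_0+M_1$, where $M_0$ has rank at most $r=\Ot(k^4)$ and
$\norm{M_1}_\infty\le\zeta^2$.
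\end{lemma}

The numbers $p,q,r$ are explicit functions of the parameters. The
algorithm does not compute $\nu$.

\subsection{The complete algorithm}

The entry $M(x,y)$ is the probability of remaining in $U$ for $q$ hops
and then exiting at $y$. Algorithm~\ref{alg:static} simulates $q$ hops.
If they remain in $U$, it discards the state reached and samples from row
$x$ of $M$, normalized. The construction is abandoned if some $C^0(x)$ is
large.

\begin{algorithm}[h]
\caption{Exit sampling for a fixed set with $|U|>k$}\label{alg:static}
\Proc{$\op{Build}(U)$}{
 Compute the cells, and run $\op{Build}$ on each distinct cell $C(x)$\;
 Draw a standard Gaussian matrix $\Psi$ with
 $\lceil(\sqrt r+2\Lambda+1)^2\rceil$ rows and $N$ columns\;
 Compute $M_\Psi\approx\Psi M$, and let the rows of $B$ be an orthonormal
 basis of its row space\;
 Compute $M_B\approx MB^{\mathsf T}$, and represent
 $\widetilde M=M_BB$ by its two factors\;
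 Store partial sums of the columns of $B$ in a balanced binary tree over
 $\partial U$\;
}
\Proc{$\op{Sample}(U,x)$}{
 $y\leftarrow x$\;
 \lFor{$q$ rounds, while $y\in U$}{$y\leftarrow\op{Sample}(C(y),y)$}
 \lIf{$y\notin U$}{\Return $y$}
 Descend the tree, choosing each child in proportion to the positive part
 of the sum of $\widetilde M(x,\cdot)$ below it (either child if both
 vanish); \Return the leaf\;
}
\end{algorithm}

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:cells}]
Each scale and test vector needs one solve, and sorting then gives the
cells. A standard Cauchy variable exceeds $t$ in absolute value with
probability at most $1/t$, which bounds the test vectors. In (a), the
approximate images differ by at least $\eta$, so the true ones differ by
at least $\eta/2$.

For (b), suppose $\norm{\mu_x^j-\mu_y^j}_1>\kappa$, and let $g$ be one
Cauchy vector. By stability of the Cauchy law,
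$|\langle\mu^j_x-\mu^j_y,g\rangle|>\kappa$ with probability at least
$1/2$. Also $\norm g_\infty\le8N$ with probability at least $7/8$, and
\[
 \E\bigl[|g(z)|;\ |g(z)|\le8N\bigr]=\tfrac1\pi\ln(1+64N^2)\le\Lambda.
\]
By Markov's inequality, $\langle\mu^j_x,|g|\rangle\le8\Lambda$ with
probability at least $3/4$. So with probability at least $1/4$, one of
$h=g^+,g^-$ satisfies both
$|\langle\mu_x^j-\mu_y^j,h\rangle|>\kappa/2$ and
$\langle\mu^j_x,h\rangle\le8\Lambda$. The corresponding coordinates of
$\Phi^j(x)$ and $\Phi^j(y)$ then differ by at least
\[
 \ln\Bigl(1+\frac{\kappa/2}{1+8\Lambda}\Bigr)
 \ge\frac{\kappa}{36\Lambda}>7\eta\ell .
\]
Within a cell they differ by at most
$2\eta(2\ell+1)+\eta/2\le7\eta\ell$. Hence $x$ and $y$ share a cell with
probability at most $(3/4)^\ell\le\zeta$, given accurate solves. A union
bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dom}]
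Start at $x$ and hop until time $\tau$. Let $s_a$ be the time at which
$a$ hops have been completed, with $s_a=\tau$ after the last hop.

\emph{Counting hops.} Start a fresh $j$-clock at any stopping time. Its
\emph{window} runs from that time to its first ring, inclusive. We claim
that the expected number of hops of scale $j$ that begin in the window is
at most $p_0=1+\lceil24\ell\Lambda^2/\eta^2\rceil$.

Shift time so that the window is $[0,\sigma]$. For a test vector $h$, let
\[
 Y_t=1+\E\bigl[h(X_\sigma)\mathbf 1_{\sigma<\tau}\bigm|
 X_0,\dots,X_t\text{ and the rings before time }t\bigr].
\]
This is a martingale with values in $[1,1+1/\zeta]$. When $t\le\sigma$
and $t<\tau$, the value $\ln Y_t$ is the $h$-coordinate of $\Phi^j(X_t)$.
Let $u_0\le u_1\le\cdots$ list the times $s_a$ from the start of the
window onward, and let $\psi(z)=z-1-\ln z\ge0$. Optional stopping gives
\[
 \E\sum_a\psi(Y_{u_{a+1}}/Y_{u_a})
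 =\E\sum_a(\ln Y_{u_a}-\ln Y_{u_{a+1}})
 \le\ln(1+1/\zeta)\le\Lambda^2 .
\]
Every hop that begins in the window, except the last, ends in $U$ by time
$\sigma$. If its scale is $j$, Lemma~\ref{lem:cells}(a) shows that
$\ln Y$ changes by at least $\eta/2$ for some $h$. That term of the sum
is then at least $\eta^2/12$. Adding over the $2\ell$ test vectors proves
the claim.

Keeping each ring of a $j$-clock with probability $1/2$ gives a
$(j+1)$-clock. Its window consists of consecutive windows of the
$j$-clock, two in expectation. So in expectation at most $2p_0$ hops of
scale $j$ begin in the window of a $(j+1)$-clock.

\emph{Some clock rings.} For each $j\le J$, start an independent
$(j+1)$-clock when the first hop of scale $j$ begins. Let $\rho_j$ be the
time of its first ring, or $\infty$ if there is no such hop. Put
$p=32p_0(J+1)$. By Markov's inequality, with probability at least $15/16$
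fewer than $p$ hops begin within the window of their own scale. On this
event, $s_p<\tau$ implies $\rho_j<s_p$ for some $j$. Moreover,
$\Pr[\rho_J<\tau]\le2^{-J-1}T\le1/64$. Therefore
\begin{equation}\label{eq:split}
 Q^p(x,y)\le e(y)+\sum_{j<J}\Pr[\rho_j<s_p<\tau,\ X_{s_p}=y],
 \qquad \norm e_1\le\tfrac1{16}+\tfrac1{64}.
\end{equation}

\emph{The position at the ring is dominated.} For each scale $j\ge1$ and
each large cell of that scale, choose a state $c$ of the cell. Let
$\nu_0$ be the sum of the resulting vectors $\mu^j_c$. Each grid has
fewer than $k$ large cells, so $\norm{\nu_0}_1=\Ot(k)$.

Fix $j<J$. The first hop of scale $j$ begins at a state $x'$ for which
$C^{j+1}(x')$ is large. Put $\lambda(z)=\Pr[\rho_j<\tau,X_{\rho_j}=z]$.
This vector is a mixture, of total weight at most one, of such vectors
$\mu^{j+1}_{x'}$. By Lemma~\ref{lem:cells}(b),
$\sum_z(\lambda(z)-\nu_0(z))_+\le\kappa$.

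Let $\lambda(z,C,a)$ be the probability that $\rho_j<\min(s_p,\tau)$,
that $X_{\rho_j}=z$, and that the hop then in progress uses the cell
$C\ni z$ and is hop number $p-a$. Here $0\le a<p$. These probabilities
sum over $(C,a)$ to at most $\lambda(z)$, so
\[
 \sum_{z,C,a}\bigl(\lambda(z,C,a)-\nu_0(z)\bigr)_+\le\kappa .
\]
By the Markov property, the $j$th term of the sum in~\eqref{eq:split}
equals $\sum_{z,C,a}\lambda(z,C,a)(H_CQ^a)(z,y)$, where $H_C$ is
restricted to columns in $U$. Up to an error of $\ell_1$ norm $\kappa$,
it is therefore at most
\[
 \nu_1(y)=\sum_z\nu_0(z)\sum_{C\ni z}\sum_{a<p}(H_CQ^a)(z,y).
\]
The measure $\nu=J\nu_1$ has mass $\Ot(k)$ and does not depend on $x$.
The total excess is at most $\frac1{16}+\frac1{64}+J\kappa<\frac18$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Let $w=\Ot(k)$ be an upper bound on $\norm\nu_1$ with $w\ge1$, and put
$A(x,y)=\min\{Q^p(x,y),\nu(y)\}$. Then $\norm{Q^p-A}_\infty\le1/8$, so
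$\norm{Q^{2p}-A^2}_\infty\le1/4$.

As an operator on $L^2(\nu)$, the matrix $A$ has kernel bounded by $1$,
and hence Hilbert--Schmidt norm at most $w$. Truncating its singular
value decomposition gives $A'$ of rank at most $\lceil16w^4\rceil$, with
$A-A'$ of operator norm at most $1/(4w)$ on $L^2(\nu)$. For every $f$,
\[
 \norm{Af}_\infty\le\sqrt w\,\norm f_{L^2(\nu)}
 \qquad\text{and}\qquad
 \norm f_{L^2(\nu)}\le\sqrt w\,\norm f_\infty .
\]
Thus $\norm{A^2-AA'}_\infty\le1/4$. So $Q^{2p}=AA'+F$ with
$\norm F_\infty\le1/2$. For $m=2\Lambda^2$,
\[
 Q^{2pm}=F^m+\sum_{a<m}F^a(AA')Q^{2p(m-1-a)} .
\]
The sum has rank at most $m\lceil16w^4\rceil$, and
$\norm{F^m}_\infty\le\zeta^2$. Multiply by $H_U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
A product with $Q$ or $Q^{\mathsf T}$ takes one solve per cell, and hence
$\Ot(N)$ time. Since $Q$ and $H_U$ are substochastic, errors add over
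successive products. So we can apply $M$ or $M^{\mathsf T}$ to a vector
in $\Ot(N)$ time, and compute $M_\Psi$ and $M_B$ to spectral error
$\zeta^2$. Apart from recursion, \op{Build} costs $\Ot(Nk^{O(1)})$.

Write $M_0=OD$, where $O$ has at most $r$ orthonormal columns. The matrix
$\Psi O$ is standard Gaussian. The singular values of an $a\times a'$
standard Gaussian matrix, $a\ge a'$, lie within $\sqrt{a'}+t$ of
$\sqrt a$, except with probability $2e^{-t^2/2}$~\cite{DS01}. So, except
with negligible probability, $\sigma_{\min}(\Psi O)\ge1$ and
$\norm\Psi_2=2^{O(\Lambda)}$. Let $\Pi=B^{\mathsf T}B$. From
$M_\Psi(I-\Pi)=0$ we get
\[
 \norm{M_0(I-\Pi)}_2\le\norm{\Psi M_0(I-\Pi)}_2
 \le\norm{\Psi M_0-M_\Psi}_2\le2^{O(\Lambda)}\zeta^2 .
\]
Consequently $\norm{M-\widetilde M}_\infty\le2^{O(\Lambda)}\zeta^2\le\zeta$.

The simulated hops remain in $U$ with probability $\norm{M(x,\cdot)}_1$.
So with exact hops and with $M$ in place of $\widetilde M$, the output
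has law $H_U(x,\cdot)$. Now consider a tree node whose children have true
masses $a,a'$ and computed weights $u,u'\ge0$. If $u+u'>0$, then
\[
 (a+a')\Bigl|\frac u{u+u'}-\frac a{a+a'}\Bigr|
 =\frac{|(a'-u')u+(u-a)u'|}{u+u'}\le|a-u|+|a'-u'| .
\]
If $u=u'=0$, the right side is $a+a'$, which again bounds the weighted
error. Summing over one level of the tree gives at most $\zeta$. Hence
using $\widetilde M$ adds total variation error at most $\Lambda\zeta$.

Each level of recursion divides the set size by at least $k$, so the
depth is at most $L$. Each level multiplies the total size of the sets by
$\Ot(1)$, and the number of calls by $q=\Ot(1)$. The time bounds follow,
and the errors sum to a negligible amount.
\end{proof}

\section{Extending the method to a growing set}\label{sec:dynamic}

Suppose for now that there are at most $n$ operations. We call the $t$th
insertion \emph{update $t$}, and a superscript $t$ denotes a value after
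that update.

\subsection{Layers and tokens}

Fix nested sets of \emph{terminals}
\[
 V=W_0\supseteq W_1\supseteq\dots\supseteq W_{L-1}\supseteq W_L=\varnothing .
\]
For $1\le i<L$, each state of $W_{i-1}$ belongs to $W_i$ independently
with probability $1/k$. The coins are flipped when the state is inserted.
Write $W_i^t=W_i\cap S^t$. Put
\[
 \theta=\frac1{8L\Lambda},\qquad b=\lceil8\Lambda^2/\theta^2\rceil,\qquad
 \theta_t=\theta\,(\Lambda-\ord(t)),
\]
where $2^{\ord(t)}$ is the largest power of two dividing $t$. Then
$\theta\le\theta_t\le1/(8L)$.

\emph{Layer $i$} maintains a growing set $E_i^t\subseteq S^t\setminus W_i$,
with $E_0^t=\varnothing$. When a state $x$ is inserted, we place $b$
\emph{tokens} at $x$ in each layer, and call $x$ their owner. In every
update, each token that finds itself in $E_i^t$ \emph{moves} to a sample
from the exit law of $E_i^t$. The tokens of $x$ are thus samples from
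$H_{E_i^t}(x,\cdot)$.

For $i\ge1$, define
\[
 \phi_i^t(x)=H_{E_{i-1}^t}(x,W_{i-1}^t).
\]
Let $\widetilde\phi_i^t(x)$ be the fraction of the tokens of $x$ in layer
$i-1$ that lie in $W_{i-1}^t$, and let it be zero for $x\notin S^t$. Both
quantities are nondecreasing in $t$, because a walk that exits at a
terminal of its layer never moves again. Starting from
$F_i^0=\varnothing$, set
\begin{equation}\label{eq:rule}
 F_i^t=F_i^{t-1}\cup\{x\in S^t:\widetilde\phi_i^t(x)\ge\theta_t\},
 \qquad E_i^t=F_i^t\setminus W_i .
\end{equation}
Informally, layer $i$ takes a state once the layer below no longer
carries it reliably toward the outside of $S$. With a fixed threshold, on
a path, $F_i$ could gain one state at a time and the same tokens would
move again and again. The varying threshold groups these gains into
batches.

A state of $W_{i-1}^t$ has $\widetilde\phi_i^t=1$. A state outside
$E_{i-1}^t\cup W_{i-1}^t$ has had $\widetilde\phi_i=0$ at all times up to
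$t$. Hence
\begin{equation}\label{eq:nested}
 W_{i-1}^t\subseteq F_i^t\subseteq E_{i-1}^t\cup W_{i-1}^t,\qquad
 F_i^t=E_i^t\cup W_i^t,\qquad F_1^t=S^t,\qquad F_L^t=E_L^t .
\end{equation}

\subsection{The complete algorithm}

It remains to sample from the exit law of $E_i^t$. Let $O_i^t$ be the set
of owners of the tokens that move in layer $i$ during update $t$. It is
known before they move, and
$E_i^t\setminus E_i^{t-1}\subseteq O_i^t\subseteq E_i^t$. For $a\le t$,
put
\[
 U_i(a,t)=\bigcup_{a<u\le t}O_i^u,
 \qquad\text{so that}\qquad
 E_i^t\setminus E_i^a\subseteq U_i(a,t)\subseteq E_i^t .
\]
This set contains the new states, together with the old states whose
tokens have met them. For $0\le h\le L$, let $t_h$ be $t$ rounded down to
a multiple of $k^h$. Thus $t_0=t$ and $t_L=0$. For each $h<L$ we keep the
sampler of Theorem~\ref{thm:static} for $U_i(t_{h+1},t_h)$. In
Algorithm~\ref{alg:dynamic}, $\op{Leave}(i,h,x)$ uses these samplers to
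exit $E_i^{t_h}$.

\begin{algorithm}[h]
\caption{Exit sampling for a growing set}\label{alg:dynamic}
\Proc{$\op{Insert}(v)$}{
 $t\leftarrow t+1$; add $v$ to $S$, flip its terminal coins, and create
 its tokens\;
 \For{$i=1,\dots,L$}{
  Compute $F_i^t$ and $E_i^t$ by~\eqref{eq:rule}, and find $O_i^t$\;
  \lFor{each $h<L$ with $k^h\mid t$}{$\op{Build}(U_i(t_{h+1},t_h))$}
  Move each token of layer $i$ at a state $y\in E_i^t$ to
  $\op{Leave}(i,0,y)$\;
 }
}
\Proc{$\op{Leave}(i,h,x)$}{
 \While{$x\in E_i^{t_h}$}{
  $x\leftarrow\op{Sample}(U_i(t_{h+1},t_h),x)$\;
  $x\leftarrow\op{Leave}(i,h+1,x)$\;
 }
 \Return $x$\;
}
\Proc{$\op{Exit}(x)$}{
 \While{$x\in S$}{
  \lFor{$i=L,L-1,\dots,1$}{$x\leftarrow\op{Leave}(i,0,x)$}
 }
 \Return $x$\;
}
\end{algorithm}

\subsection{Layer guarantees and the main result}

An execution is \emph{ideal} if \op{Sample} is exact. Call an ideal
execution \emph{accurate} if the following holds for all $i$, all times
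$a\le t$, all $x\in S^a$, and both choices $A=W_i^a$ and $A=E_i^t$:
\begin{equation}\label{eq:acc}
 \begin{gathered}
 \text{the fraction of the tokens of $x$ in layer $i$ that lie in $A$
 after update $a$}\\
 \text{is within $\theta/4$ of $H_{E_i^a}(x,A)$.}
 \end{gathered}
\end{equation}
The \emph{transcript} is the sequence of the user's operations and their
answers. The next three lemmas concern ideal executions and are proved in
Section~\ref{sec:proofs}.

\begin{lemma}[Independence]\label{lem:indep}
The transcript has exactly the intended law. Conditionally on it, the
terminals have their original law, and the tokens follow independent
walks, observed at their exit times from the sets $E_i^t$. The execution
is accurate except with negligible probability.
\end{lemma}

\begin{lemma}[Short loops]\label{lem:loops}
Consider a call of \op{Leave} or \op{Exit}, and suppose that all
instances of~\eqref{eq:acc} determined so far hold. Then each round of
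its while loop is the last with conditional probability at least $1/2$.
\end{lemma}

\begin{lemma}[Few moves]\label{lem:moves}
Conditionally on the transcript, the expected total number of token moves
is $\Ot(kn)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Run $\Lambda^2$ independent copies of Algorithm~\ref{alg:dynamic}, and
answer queries with the first copy still in use. Discard a copy when its
number of moves is about to exceed twice the bound in
Lemma~\ref{lem:moves}. Stop with failure if no copy remains, if a
construction is abandoned, or if a while loop exceeds $\Lambda^2$ rounds.

\emph{Time.} With these caps, a call of \op{Leave} or \op{Exit} makes
$\Lambda^{O(L)}$ calls of \op{Sample}, so it costs $\Oh(1)$. For each
$h$, an update $u$ belongs to at most $k$ of the intervals
$(t_{h+1},t_h]$ that are ever built. The sets passed to \op{Build}
therefore have total size at most $kL$ times the number of moves. They
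cost $\Oh(n)$ in all.

For the bookkeeping, store at each state the tokens waiting there, and
keep $S\setminus F_i$ in a heap ordered by $\widetilde\phi_i$. Each token
raises its owner's value at most once. This adds $\Ot(1)$ time per token
and per move. The total time is always $\Oh(n)$.

\emph{Error.} Consider first the ideal execution of all copies, without
caps. The argument for Lemma~\ref{lem:indep} shows that the copies'
terminals and tokens are independent given the transcript. By Markov's
inequality, all copies exceed the cap on moves with probability at most
$\zeta$. Until the first failure, the copies in use make $2^{O(\Lambda)}$
calls. By Lemmas~\ref{lem:indep} and~\ref{lem:loops}, the probability
that one of them exceeds $\Lambda^2$ rounds is negligible. Each
construction uses fresh randomness, and Theorem~\ref{thm:static} covers
all starting states. So we can couple the real and ideal executions call
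by call, and they differ with negligible probability. This is below
$\delta$.

Finally, if $n$ is unknown, use the bounds $n=2,4,8,\dots$ in turn, with
errors $\delta/n$. At each doubling, start afresh and replay the earlier
insertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Make the chain binary. Let each original state $u$ move to a new
absorbing state $u^\dagger$ with probability $\alpha$, and to the root of
its tree otherwise. Every finite set without absorbing states is
$T$-transient for $T=O(\log(2\Delta)/\alpha)$.

Start with $x=s$. While $x$ is not absorbing, output $x$ if it is an edge
state, call $\op{Insert}(x)$, and set $x\leftarrow\op{Exit}(x)$. On
reaching $u^\dagger$, output $u$. With exact answers, the strong Markov
property shows that $x$ runs through the distinct states of one walk in
order of first visit. The output is then the record.

From a new original state or a new tree node, the walk either stops or
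descends through new tree nodes to a new edge state. So there are
$O(\log(2\Delta))$ operations per item; we halt if a sampling error
violates this bound. Theorem~\ref{thm:ds} now gives the claim.
\end{proof}

\section{Proofs of the layer guarantees}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:indep}}

Each round of \op{Leave} takes at least one step of the chain, because
$E_i^{t_h}=U_i(t_{h+1},t_h)\cup E_i^{t_{h+1}}$. So does each round of
\op{Exit}, because a state of $S$ in $W_{i-1}\setminus W_i$ belongs to
$E_i$ by~\eqref{eq:nested}. Both loops therefore end almost surely.

Apply Lemma~\ref{lem:compose}, by downward induction on $h$. Given the
entire past, a token at $y$ moves according to $H_{E_i^t}(y,\cdot)$, and
$\op{Exit}(x)$ returns a sample from $H_S(x,\cdot)$. Neither law depends
on the sets $U_i(a,t)$. Hence the transcript, terminals, and token
positions have the same joint law as in the following experiment. First
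generate the whole transcript, using true exit laws. Then draw the
terminals. Then give each token its own independent walk, and compute the
layers in increasing order of $i$ by~\eqref{eq:rule}.

In this experiment, all the sets $E_i^t$ and $W_i^t$ are determined
without looking at the walks of layer $i$. By Hoeffding's inequality,
each instance of~\eqref{eq:acc} fails with probability at most
$2e^{-b\theta^2/8}\le2e^{-\Lambda^2}$. There are $O(Ln^3)$ instances.
\qed

\subsection{Proof of Lemma~\ref{lem:loops}}

Consider a round of $\op{Leave}(i,h,\cdot)$, and write $a=t_{h+1}$ and
$u=t_h$. We may assume $a<u$, since otherwise one round suffices. The
call of \op{Sample} leads to a state $x\notin U_i(a,u)$. If
$x\notin E_i^u$, the loop ends. Otherwise $x\in E_i^a$, and none of its
tokens moved in updates $a+1,\dots,u$. They were therefore all outside
$E_i^u$ after update $a$. By~\eqref{eq:acc},
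$H_{E_i^a}(x,E_i^u)\le\theta/4$. So the recursive call ends outside
$E_i^u$ with probability at least $1/2$.

Now consider a round of \op{Exit}. After the step with $i=L$, we have
$x\notin E_L^t=F_L^t$. Suppose $x\notin F_i^t$ for some $i\ge2$.
By~\eqref{eq:rule} and~\eqref{eq:acc},
\[
 \phi_i^t(x)\le\theta_t+\theta/4\le1/(4L).
\]
So with probability at least $1-1/(4L)$, the next step ends outside
$E_{i-1}^t\cup W_{i-1}^t=F_{i-1}^t$. With probability at least $3/4$, the
round thus ends outside $F_1^t=S^t$. \qed

\subsection{Proof of Lemma~\ref{lem:moves}}

We use the experiment from the proof of Lemma~\ref{lem:indep}. Fix a
token of layer $i\ge1$. Condition on the transcript, on
$W_0,\dots,W_{i-1}$, and on the tokens of the lower layers. These
determine $F_i^t$, $\phi_i^t$, and $\widetilde\phi_i^t$ for all $t$.
Assume that $|\widetilde\phi_i^t-\phi_i^t|\le\theta/4$ throughout. This
fails with negligible probability, and a token moves at most $n$ times,
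so the failure contributes $O(1)$ to its expected number of moves.

Drop the subscript $i$ from $\phi$, $E$, and $F$. Let $y_t$ be the
position of the token after update $t$. For updates after the one that
created it, define its \emph{gain}
\[
 g_t=\phi^t(y_{t-1})-\phi^{t-1}(y_{t-1})\ge0 .
\]
We charge moves to gains, gains to visits to $W_{i-1}$, and these visits
to the sampling of $W_i$.

\emph{Moves are paid for by gains.} Suppose the token moves at update $t$
and next at update $t'$, where $\ord(t')\le\ord(t)$. Put
$u=t'-2^{\ord(t')}$. Then $t\le u<t'$ and $\ord(u)>\ord(t')$, so
$\theta_u\le\theta_{t'}-\theta$. Between the two moves the token waits at
a state $y$ that joins $F$ exactly at update $t'$. By~\eqref{eq:rule},
$\widetilde\phi^{u}(y)<\theta_u$ and
$\widetilde\phi^{t'}(y)\ge\theta_{t'}$. Hence
\[
 g_{u+1}+\dots+g_{t'}=\phi^{t'}(y)-\phi^u(y)\ge\theta/2 .
\]
A sequence of moves along which $\ord$ strictly increases has length at
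most $\Lambda$. Therefore
\begin{equation}\label{eq:m1}
 \#\{\text{moves}\}\le\Lambda\Bigl(1+\frac2\theta\sum_tg_t\Bigr).
\end{equation}

\emph{Gains are paid for by terminal visits.} Condition also on $W_i$.
Let $Z$ be the number of updates in which the token's walk takes a step
from a state of $W_{i-1}$. By~\eqref{eq:nested},
$E^t\setminus W_{i-1}\subseteq E_{i-1}^t$, so $\phi^t$ is harmonic on
$E^t\setminus W_{i-1}$. It takes values in $[0,1]$. Optional stopping at
the first visit to $W_{i-1}$, or at the exit from $E^t$, gives
\[
 \E[\phi^t(y_{t-1})-\phi^t(y_t)]
 \le\Pr[\text{update $t$ is counted in }Z].
\]
Now $g_t=[\phi^t(y_t)-\phi^{t-1}(y_{t-1})]+[\phi^t(y_{t-1})-\phi^t(y_t)]$,
and the first bracket telescopes. Thus
\begin{equation}\label{eq:m2}
 \E\sum_tg_t\le1+\E Z .
\end{equation}

\emph{Each terminal is charged logarithmically often.} Let $E$ be the
final set of the layer. Let $e(v)$ be the update at which $v$ joins it,
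with $e(v)=\infty$ for $v\notin E$. The token's step from $X_m$ is taken
during update $\max_{m'\le m}e(X_{m'})$.

Fix $w\in W_{i-1}\cap E$, and suppose the walk reaches $w$ before leaving
$E$. Let $D_1,D_2,\dots$ be the maxima of $e$ over its successive
excursions from $w$, where an excursion that never returns has value
$\infty$. Up to the first infinite value, these are independent copies of
one variable $D$. The number of updates with a step from $w$ is at most
one plus the number of finite values at which $D_1,D_2,\dots$ attains a
new maximum. A value $j$ is such a new maximum with probability
\[
 \frac{\Pr[D=j]}{\Pr[D\ge j]}\le\ln\frac{\Pr[D\ge j]}{\Pr[D\ge j+1]} .
\]
The sum over $j$ is at most $\ln(1/\Pr[D=\infty])$. Here
$1/\Pr[D=\infty]$ is the expected number of visits to $w$ before leaving
$E$, starting at $w$, which is at most $T$. Let $K$ be the number of
distinct states of $W_{i-1}$ visited before leaving $E$. We have shown
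\begin{equation}\label{eq:m3}
 \E Z\le(1+\ln T)\,\E K .
\end{equation}

\emph{Few terminals are visited.} For $i<L$, fix the walk and average
over $W_i$. Each new state of $W_{i-1}\cap S$ that it meets lies in $W_i$
with probability $1/k$, and is then outside $E$. So $\E K\le k$. For
$i=L$, we have $K\le|W_{L-1}\cap S|$. Averaging over the terminals, this
has expectation at most $n/k^{L-1}\le k$.

By \eqref{eq:m1}--\eqref{eq:m3}, the token moves $\Ot(k)$ times in
expectation. At most $nbL=\Ot(n)$ tokens can move. \qed

\section{One active set for all diffusions}\label{sec:diff}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
\emph{Growing the set.} Let $N=\lceil C\eps^{-1}\log^2(1/\eps)\rceil$ for
a large constant $C$. Start with $S_0=\varnothing$ and release $N$
particles from $s$, one at a time. Particle $a$ stops at its first vertex
outside $S_{a-1}$. A vertex $u$ joins the set once $d_u$ particles have
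stopped there. The final set $S$ has $\vol(S)\le N$.

We keep count of the edges leaving the set. If a new vertex would
complete the component of $s$, we return that component, for
which~\eqref{eq:universal} is trivial. For a proper subset $S$ of the
component, the expected number of visits to $y$ before exit is at most
$d_yR_{\mathrm{eff}}(y,V\setminus S)\le d_y|S|$. So $S$ is
$N^2$-transient. In the binary chain, insert each vertex together with
its tree. The process then takes $O(N)$ operations with
$T=O(N^2\log N)$. By Theorem~\ref{thm:ds}, it can be sampled with error
$\eps/2$ in $\eps^{-1-o(1)}$ time. We analyze the exact process.

\emph{The average exit law is flat.} Let $c_a(u)\le d_u$ count the first
$a$ particles that stop at $u$, and put
$m_a(u)=\sum_{a'<a}H_{S_{a'}}(s,u)$. A Bernoulli variable $I$ of mean $h$
has $\E e^{-I}\le e^{-h/2}$. So $\exp(m_a(u)/2-c_a(u))$ is a
supermartingale. For $u\ne s$, it equals $1$ until $u$ has a neighbor in
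the set. Consequently,
\[
 \Pr[m_N(u)\ge2(d_u+z)]\le
 e^{-z}\Pr[u=s\text{ or $u$ has a neighbor in }S].
\]
These bounds sum to at most $(N+1)e^{-z}$. Take $z=\ln(2(N+1)/\eps)$ and
$\beta=2(1+z)/N$. With probability at least $1-\eps/2$, either we stop
early or the probability vector $\mu=m_N/N$ satisfies
$\mu(u)\le\beta d_u$ for all $u$.

\emph{All times at once.} Fix sets with this property. For a fresh walk
and a uniform $a\in\{0,\dots,N-1\}$, the stopping time $\tau_{S_a}$ is at
most $\tau_S$, and the position at that time has law $\mu$. Hence the
left side of~\eqref{eq:universal} is at most $\sum_u\mu(u)f(u)$, where
$f(u)=\sup_{j\ge0}P^j(u,v)$.

Use $L^p$ norms weighted by degree, with $1/p+1/q=1$. Starr's maximal
inequality~\cite{Sta66} states that
$\norm{\sup_jP^{2j}g}_p\le q\norm g_p$ for reversible $P$ and $g\ge0$.
Applying it to $\mathbf 1_v$ and $P\mathbf 1_v$ gives
$\norm f_p\le2qd_v^{1/p}\le2qd_v$. Also
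$\norm{\mu/d}_q^q=\sum_u\mu(u)(\mu(u)/d_u)^{q-1}\le\beta^{q-1}$. With
$q=\ln(1/\beta)$, H\"older's inequality yields
\[
 \sum_u\mu(u)f(u)\le2e\beta\ln(1/\beta)\,d_v\le\eps d_v/2
\]
when $C$ is large. This proves~\eqref{eq:universal}.

\emph{Evaluating a diffusion.} PPR and the heat kernel are mixtures of
the vectors $P^j(s,\cdot)$. By~\eqref{eq:universal}, replacing $P$ by
$P_S$ changes coordinate $v$ by at most $\eps d_v/2$. It remains to
compute the restricted vector to error $\eps/2$.

Suppose $S$ is a proper subset of the component. PPR takes one solve with
$I-(1-\alpha)P_S$. Its inverse has $\infty$-norm at most $N^2$ for every
$\alpha$, so Lemma~\ref{lem:solve} applies. For the heat kernel, there is
a polynomial $p_D$ of degree $D$ with
\[
 \sup_{x\ge0}\bigl|e^{-x}-p_D((1+x/D)^{-1})\bigr|=O(D2^{-D})
\]
by~\cite{SSV75}; see also~\cite{OSV12}. Chebyshev interpolation finds
such a polynomial, up to a further factor $O(\log D)$ in the error. It is
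bounded on $[0,1]$, so its coefficients are $2^{O(D)}$. The matrix
$t(I-P_S)$ is similar to a positive semidefinite one, by a diagonal
scaling of condition number at most $\sqrt N$. So $D=O(\log N)$ suffices,
and we need $D$ solves of the PPR type with $\alpha=D/(D+t)$.

If $S$ is the whole component, its spectral gap is at least $N^{-2}$. For
$\alpha\le\eps/N^2$, or $t\ge N^2\ln(1/\eps)$, the stationary
distribution is an ACL $\eps$-approximation. Otherwise the same solves
apply, since $1/\alpha=N^{O(1)}$ in each of them.
\end{proof}

\begin{thebibliography}{BKPPT14}\small

\bibitem[AB14]{AB14} M.~Ath\`enes and V.~V. Bulatov. Path factorization
approach to stochastic simulations. \emph{Phys. Rev. Lett.}, 2014.

\bibitem[ABS15]{ABS15} S.~Arora, B.~Barak, and D.~Steurer. Subexponential
algorithms for unique games and related problems. \emph{J. ACM}, 2015.

\bibitem[ACL06]{ACL06} R.~Andersen, F.~Chung, and K.~Lang. Local graph
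partitioning using PageRank vectors. \emph{FOCS}, 2006.

\bibitem[AJSS19]{AJSS19} A.~Ahmadinejad, A.~Jambulapati, A.~Saberi, and
A.~Sidford. Perron--Frobenius theory in nearly linear time. \emph{SODA},
2019. arXiv:1810.02348.

\bibitem[BF96]{BF96} G.~Barnes and U.~Feige. Short random walks on
graphs. \emph{SIAM J. Discrete Math.}, 1996.

\bibitem[BKPPT14]{BKPPT14} K.~Bringmann, F.~Kuhn, K.~Panagiotou,
U.~Peter, and H.~Thomas. Internal DLA: efficient simulation of a physical
growth model. \emph{ICALP}, 2014.

\bibitem[BS80]{BS80} J.~L. Bentley and J.~B. Saxe. Decomposable searching
problems I. \emph{J. Algorithms}, 1980.

\bibitem[Cha98]{Cha98} T.~M. Chan. Approximate nearest neighbor queries
revisited. \emph{Discrete Comput. Geom.}, 1998.

\bibitem[CKK+18]{CKK18} M.~B. Cohen, J.~Kelner, R.~Kyng, J.~Peebles,
R.~Peng, A.~B. Rao, and A.~Sidford. Solving directed Laplacian systems in
nearly-linear time through sparse LU factorizations. \emph{FOCS}, 2018.

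\bibitem[CWY26]{CWY26} G.~Cui, Z.~Wei, and M.~Yang. Revisiting local
push: faster algorithms and optimal query complexity for PageRank and
effective resistance. arXiv:2609.12076.

\bibitem[DF26]{DF26} A.~Dendukuri and M.~Fornace. Subnetwork sweeping of
continuous-time Markov chains. arXiv:2612.07833.

\bibitem[DGGP19]{DGGP19} D.~Durfee, Y.~Gao, G.~Goranci, and R.~Peng.
Fully dynamic spectral vertex sparsifiers and applications. \emph{STOC},
2019.

\bibitem[DS01]{DS01} K.~R. Davidson and S.~J. Szarek. Local operator
theory, random matrices and Banach spaces. \emph{Handbook of the Geometry
of Banach Spaces I}, 2001.

\bibitem[FL13]{FL13} T.~Friedrich and L.~Levine. Fast simulation of
large-scale growth models. \emph{Random Structures Algorithms}, 2013.

\bibitem[GKPZZ26]{GKPZZ26} G.~Goranci, R.~Kyng, M.~Probst Gutenberg,
Y.~Zhao, and G.~Z\"ocklein. Incremental all-pairs effective resistance in
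almost-linear time. arXiv:2612.24247.

\bibitem[HMT11]{HMT11} N.~Halko, P.-G. Martinsson, and J.~A. Tropp.
Finding structure with randomness. \emph{SIAM Review}, 2011.

\bibitem[Ind06]{Ind06} P.~Indyk. Stable distributions, pseudorandom
generators, embeddings, and data stream computation. \emph{J. ACM}, 2006.

\bibitem[KG14]{KG14} K.~Kloster and D.~F. Gleich. Heat kernel based
community detection. \emph{KDD}, 2014.

\bibitem[KM09]{KM09} J.~A. Kelner and A.~M\k{a}dry. Faster generation of
random spanning trees. \emph{FOCS}, 2009.

\bibitem[LXYZ26]{LXYZ26} R.-H. Li, Q.~Xu, Y.~Yang, and J.~Zhou. Nearly
optimal Personalized PageRank computation. arXiv:2610.06959.

\bibitem[MST15]{MST15} A.~M\k{a}dry, D.~Straszak, and J.~Tarnawski. Fast
generation of random spanning trees and the effective resistance metric.
\emph{SODA}, 2015.

\bibitem[Nov95]{Nov95} M.~A. Novotny. Monte Carlo algorithms with
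absorbing Markov chains: fast local algorithms for slow dynamics.
\emph{Phys. Rev. Lett.}, 1995.

\bibitem[OSV12]{OSV12} L.~Orecchia, S.~Sachdeva, and N.~K. Vishnoi.
Approximating the exponential, the Lanczos method and an $\Ot(m)$-time
spectral algorithm for balanced separator. \emph{STOC}, 2012.

\bibitem[PSYZ26]{PSYZ26} R.~Peng, S.~Sachdeva, J.~Yang, and Y.~Zhao.
Fully dynamic random-walk quantities on undirected expanders and
$\kappa$-uniform directed graphs. arXiv:2610.17712.

\bibitem[PVW20]{PVW20} M.~Probst Gutenberg, V.~Vassilevska Williams, and
N.~Wein. New algorithms and hardness for incremental single-source
shortest paths in directed graphs. \emph{STOC}, 2020.

\bibitem[Sch18]{Sch18} A.~Schild. An almost-linear time algorithm for
uniform random spanning tree generation. \emph{STOC}, 2018.

\bibitem[SSV75]{SSV75} E.~B. Saff, A.~Sch\"onhage, and R.~S. Varga.
Geometric convergence to $e^{-z}$ by rational functions with real poles.
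\emph{Numer. Math.}, 1975.

\bibitem[Sta66]{Sta66} N.~Starr. Operator limit theorems. \emph{Trans.
Amer. Math. Soc.}, 1966.

\bibitem[WY26]{WY26} Z.~Wei and M.~Yang. A simple active-set method for
PageRank-based local graph clustering. arXiv:2608.16339.

\bibitem[YXW+19]{YXW19} R.~Yang, X.~Xiao, Z.~Wei, S.~S. Bhowmick,
J.~Zhao, and R.-H. Li. Efficient estimation of heat kernel PageRank for
local clustering. \emph{SIGMOD}, 2019.

\bibitem[Zho26]{Zho26} B.~Zhou. Accelerated local algorithms for
personalized and regularized PageRank. arXiv:2609.14918.

\end{thebibliography}

\end{document}
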